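\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{subsection}

\newcommand{\0}{\bar 0}
\newcommand{\1}{\bar 1}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\e}{\mathfrak{e}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Gb}{\overline{G}}
\newcommand{\Gt}{\widetilde{G}}

\begin{document}

\title{Cohomological Finite Generation for Algebraic Supergroups}
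\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an algebraic supergroup with reductive even part over a field of odd characteristic. In this paper it is shown that $\HH^{\bullet}(G,A)$ is finitely generated for every finitely generated supercommutative $G$-algebra $A$. This is a common generalization of theorems of Friedlander--Suslin, Touz\'e--van der Kallen and Drupieski. It leads to a classification of the supergroups with this property in every characteristic other than two. The main new ingredient is a construction of universal cohomology classes by means of the Steinberg module. The resulting support varieties are then computed for $GL(m|n)$ and $Q(m)$ using BBW parabolic subgroups.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{} Let $G$ be an algebraic supergroup over an algebraically closed field $k$, with even subgroup $G_{\0}$ and Lie superalgebra $\g=\g_{\0}\oplus\g_{\1}$. A theory of cohomological support varieties for $G$ has to begin with a finite generation theorem. For $k=\mathbb{C}$ and $G_{\0}$ reductive, Boe, Kujawa and Nakano \cite{BKN} identified $\HH^{\bullet}(G,\mathbb{C})$ with $S^{\bullet}(\g_{\1}^{*})^{G_{\0}}$. They also proved that extension groups between finite-dimensional modules are finitely generated over this ring. D.~Grantcharov, N.~Grantcharov, Nakano and Wu \cite{GGNW} later introduced the BBW parabolic subgroups $B$ and computed $R^{\bullet}\ind_{B}^{G}\mathbb{C}$. With this computation they described the support varieties through detecting subalgebras. A recent survey is \cite{GN}.

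This theory depends on the complete reducibility of $G_{\0}$-modules. In positive characteristic the even subgroup has cohomology of its own, and this interacts with the cohomology coming from $\g_{\1}$. The purpose of this paper is to settle the finite generation problem in that setting, with arbitrary algebras of coefficients.

\subsection{} Friedlander and Suslin \cite{FS} proved that finite group schemes have finitely generated cohomology. Van der Kallen \cite{vdK} conjectured that $\HH^{\bullet}(G,A)$ is finitely generated whenever a reductive group $G$ acts on a finitely generated commutative algebra $A$. This was proved by Touz\'e and van der Kallen \cite{TvdK}, using universal classes constructed by Touz\'e \cite{Tou}. Drupieski \cite{Dr2} extended the Friedlander--Suslin theorem to finite supergroup schemes. To our knowledge, the analogue of van der Kallen's conjecture for supergroups has remained open, even for $GL(m|n)$.

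Call $G$ \emph{quasi-reductive} if the identity component of $(G_{\0})_{\mathrm{red}}$ is reductive. This class contains all reductive groups, all finite supergroup schemes and all classical supergroups. Our main result is the following.

\begin{theorem}\label{T:main}
Let $k$ have characteristic $p>2$ and let $G$ be quasi-reductive. Let $A$ be a finitely generated supercommutative $G$-algebra, and let $M$ be a finitely generated $A$-module with a compatible $G$-action. Then
\begin{itemize}
\item[(a)] $\HH^{\bullet}(G,A)$ is a finitely generated $k$-algebra;
\item[(b)] $\HH^{\bullet}(G,M)$ is a finitely generated $\HH^{\bullet}(G,A)$-module.
\end{itemize}
\end{theorem}

Cohomology commutes with field extensions, so the theorem also holds over fields that are not algebraically closed. Neither hypothesis can be dropped, as the following classification shows.

\begin{corollary}\label{C:class}
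Let $G$ be an algebraic supergroup over an algebraically closed field of characteristic $p\neq 2$. The following are equivalent.
\begin{itemize}
\item[(a)] $A^{G}$ is finitely generated for every finitely generated supercommutative $G$-algebra $A$.
\item[(b)] $\HH^{\bullet}(G,A)$ is finitely generated for every such $A$.
\item[(c)] Either $p>0$ and $G$ is quasi-reductive, or $p=0$ and every $G$-module is completely reducible.
\end{itemize}
\end{corollary}

Thus $GL(m|n)$ with $m,n\geq 1$ has cohomological finite generation in every odd characteristic, although already its rings of invariants can fail to be finitely generated over $\mathbb{C}$.

\subsection{} Our proof uses the theorem of Touz\'e and van der Kallen for ordinary reductive groups. It shows that the Lyndon--Hochschild--Serre spectral sequence for the Frobenius kernel $G_{1}\subseteq G$ starts with a finitely generated algebra. The difficulty is to find enough permanent cycles. For this one needs classes in $\HH^{2a}(G,\Gamma^{a}(\g_{\0}^{(1)}))$ for all $a$, where $\Gamma^{a}$ is the divided power. For $GL_{n}$, Touz\'e obtained such classes from the cohomology of strict polynomial bifunctors. Super versions of some of his tools are developed in \cite{DK}.

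We construct the classes in a different way, which uses no functor cohomology. When $G_{\0}$ is connected reductive, we show that \emph{a cohomology class of $G_{1}$ extends to $G$ as soon as it extends to the semidirect product $G_{1}\rtimes G_{\0}$} (Theorem~\ref{T:extend}). Over the semidirect product, the required classes come from a Koszul complex.

Several ideas are borrowed. The use of the Steinberg module to split the Frobenius morphism goes back to Andersen and Haboush (see \cite[II.3.19, II.10]{Jan}). Petrov \cite{Pet}, in his work on the de Rham complex, solves a splitting problem after Frobenius pullback and then descends along a Frobenius splitting. We follow the same strategy. The Koszul description of operators of degree two is that of Avramov and Buchweitz \cite{AB}. Proposition~\ref{P:even}(b) is a form of a spectral sequence of Friedlander and Parshall \cite{FP}. Finite generation for $G_{1}$ itself is due to Drupieski \cite{Dr1,Dr2}; we reprove it in the equivariant form that is needed.

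\subsection{} By Theorem~\ref{T:main}, every finite-dimensional module $M$ for a quasi-reductive supergroup in odd characteristic has a support variety $\V_{G}(M)$. For two families we compute it by adapting the method of \cite{GGNW}. The subgroup $B$, the space $\e_{\1}$, the finite group $W_{\e}$ and the Duflo--Serganova homology $M_{x}$ are defined in Section~\ref{SS:setup}.

\begin{theorem}\label{T:bbw}
Let $p>2$. Let $G=GL(m|n)$ with $m\leq n$ and $s=2$, or let $G=Q(m)$ and $s=1$.
\begin{itemize}
\item[(a)] In the derived category of $G$-modules, $R\ind_{B}^{G}k\cong\bigoplus_{w\in\Sigma_{m}}\Pi^{s\,l(w)}k[-s\,l(w)]$.
\item[(b)] For every finite-dimensional $G$-module $M$, restriction induces a bijection
$$\{x\in\e_{\1}:\ M_{x}\neq 0\}/W_{\e}\longrightarrow\V_{G}(M).$$
\item[(c)] For finite-dimensional $M$ and $N$ one has $\V_{G}(M\otimes N)=\V_{G}(M)\cap\V_{G}(N)$.
\end{itemize}
\end{theorem}

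\subsection{} Section~\ref{S:prelim} fixes the notation and states the results quoted from the literature. The universal classes are constructed in Section~\ref{S:classes}. Theorem~\ref{T:main} and Corollary~\ref{C:class} are proved in Section~\ref{S:fg}, along with a finiteness theorem for parabolic subgroups. Section~\ref{S:bbw} contains the proof of Theorem~\ref{T:bbw} and two open questions.

\section{Preliminaries}\label{S:prelim}

\subsection{Notation} The field $k$ is algebraically closed. It has characteristic $p>2$, except in Section~\ref{SS:class}. An \emph{algebraic supergroup} is an affine supergroup scheme of finite type over $k$. Modules are rational supermodules, and $\Pi$ denotes the parity shift. Derived categories are formed with even morphisms. Cohomology groups are superspaces: the odd part of $\HH^{j}(G,M)$ consists of the morphisms $\Pi k\to M[j]$.

A \emph{$G$-algebra} is a supercommutative algebra $A$ on which $G$ acts by automorphisms. An \emph{$(A,G)$-module} is an $A$-module with a compatible $G$-action. We use the sign rule for both the cohomological degree and the parity. In particular, even classes of even degree are central.

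Shapiro's lemma, the tensor identity, and the Lyndon--Hochschild--Serre (LHS) spectral sequence with its products hold for supergroups as they do for groups (cf.\ \cite[Part I]{Jan}, \cite{Zub,Dr2}).

\subsection{Known results} We shall use the following facts.
\begin{itemize}
\item[(R1)] Let $H$ be a connected reductive group, $C$ a finitely generated commutative $H$-algebra, and $N$ a finitely generated $(C,H)$-module. Then $\HH^{\bullet}(H,C)$ is a finitely generated algebra \cite[Theorem 1.1]{TvdK}. Applying this to the square-zero extension $C\oplus N$ shows that $\HH^{\bullet}(H,N)$ is a finitely generated module over it.
\item[(R2)] A smooth affine algebraic group $H$ has reductive identity component if and only if it is geometrically reductive. The latter means that for every surjection $E\to k$ of finite-dimensional $H$-modules, $S^{d}(E)^{H}\to k$ is nonzero for some $d>0$. In this case, for $C$ and $N$ as in (R1), $C^{H}$ is finitely generated and $N^{H}$ is a finitely generated $C^{H}$-module (Haboush, Nagata, Nagata--Miyata; see \cite[Appendix to Chapter 1]{MFK}).
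\item[(R3)] If $P$ is a closed subgroup of $G$, then $G/P$ is a superscheme, and it is affine if and only if $G_{\0}/P_{\0}$ is affine \cite{MZ,MT}. In that case $\ind_{P}^{G}$ is exact \cite{Zub}. In general $R^{i}\ind_{P}^{G}N$ is the cohomology of a sheaf on $G/P$. This sheaf has a finite $G_{\0}$-equivariant filtration whose quotients are the bundles on $G_{\0}/P_{\0}$ attached to $N\otimes\Lambda^{j}((\g_{\1}/\mathfrak{p}_{\1})^{*})$ \cite[Section 2]{Bru}.
\item[(R4)] There is an isomorphism $k[G]\cong\Lambda^{\bullet}(\g_{\1}^{*})\otimes k[G_{\0}]$ of right $k[G_{\0}]$-comodule superalgebras \cite{Mas}. Consequently $k[G/G_{\0}]$ is an exterior algebra, and $\ind_{G_{\0}}^{G}N\cong\Hom_{U(\g_{\0})}(U(\g),N)$ as $\g$-modules.
\end{itemize}

\subsection{Frobenius kernels and invariants} For a supercommutative algebra $A$ and $r\geq 1$, set $A^{[r]}=\{a^{p^{r}}:a\in A_{\0}\}$. The Hopf algebra $k[G]^{[r]}$ is the coordinate ring of $G/G_{r}$, where $G_{r}$ is the $r$th Frobenius kernel. By (R4), $G/G_{r}\cong G_{\0}/(G_{\0})_{r}$. For large $r$ this group is smooth and is isogenous to $(G_{\0})_{\mathrm{red}}$.

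\begin{lemma}\label{L:inv}
Let $A$ be a finitely generated $G$-algebra and $M$ a finitely generated $(A,G)$-module.
\begin{itemize}
\item[(a)] $A^{[r]}$ is a finitely generated $G$-stable subalgebra on which $G_{r}$ acts trivially, and $M$ is a finitely generated $A^{[r]}$-module.
\item[(b)] If $G$ is quasi-reductive, then $A^{G}$ is finitely generated and $M^{G}$ is a finitely generated $A^{G}$-module.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $a$ be even, and write its coaction as $\sum a_{i}\otimes f_{i}+\sum b_{j}\otimes g_{j}$ with $a_{i},f_{i}$ even and $b_{j},g_{j}$ odd. The terms commute, and each $b_{j}\otimes g_{j}$ has square zero. Hence the coaction of $a^{p^{r}}$ is $\sum a_{i}^{p^{r}}\otimes f_{i}^{p^{r}}$, which lies in $A^{[r]}\otimes k[G]^{[r]}$. The algebra $A^{[r]}$ is generated by the $p^{r}$th powers of the even generators of $A$. Odd generators have square zero, so $A$ is finite over $A^{[r]}$.

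(b) Take $r$ large. By (a), $M^{G_{r}}$ is a finitely generated $(A^{[r]},G/G_{r})$-module. By (R2), $(A^{[r]})^{G}$ is finitely generated and $M^{G}$ is finite over it. This applies to $M=A$ as well.
\end{proof}

\subsection{The de Rham complex of $G/G_{\0}$}\label{SS:dR} Let $S=\bigoplus_{j}S^{j}$ be the algebra of polynomial functions on the vector space $\g_{\1}$, where $S^{j}$ has parity $j$. Let $\Omega$ be the de Rham complex of $G/G_{\0}$. It is a differential graded (dg) algebra of $G$-modules, and
$$\Omega^{j}\cong\ind_{G_{\0}}^{G}S^{j}.$$
By (R4), $\Omega$ is a tensor product of complexes $\Lambda(\theta)\otimes k[d\theta]$ with $\theta$ odd. Since $d(\theta(d\theta)^{j})=(d\theta)^{j+1}$, the map $k\to\Omega$ is a quasi-isomorphism in every characteristic. Filtering $\Omega\otimes M$ by the degree of forms gives a spectral sequence
\begin{equation}\label{E:dR}
E_{1}^{j,i}=\HH^{i}(G_{\0},S^{j}\otimes M)\Rightarrow\HH^{i+j}(G,M).
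\end{equation}
Its row $i=0$ is the usual relative cochain complex. This consists of the $G_{\0}$-equivariant polynomial maps $h:\g_{\1}\to M$, with differential $(dh)(y)=y\cdot h(y)$ up to sign.

\section{Construction of the universal classes}\label{S:classes}

\emph{In this section $G_{\0}$ is a smooth connected reductive group.} We write $\Gb=G/G_{1}$, which is again connected reductive. We regard $\Gb$-modules as $G$-modules by inflation.

\subsection{An extension criterion} Consider the fibre product
$$\Gt=G\times_{\Gb}G_{\0},$$
with projections $\mu:\Gt\to G$ and $\nu:\Gt\to G_{\0}$. The map $\mu$ is a quotient map with kernel $J=1\times(G_{\0})_{1}$. The map $\nu$ has kernel $G_{1}\times 1$, and it is split by the diagonal embedding of $G_{\0}$. Therefore $\Gt\cong G_{1}\rtimes G_{\0}$, with $G_{\0}$ acting by conjugation. We identify $G_{1}$ with $G_{1}\times 1$, so that $\mu$ is the identity on $G_{1}$.

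\begin{theorem}\label{T:extend}
For every $G$-module $M$ there is a map
$$r:\HH^{\bullet}(\Gt,\mu^{*}M)\to\HH^{\bullet}(G,M)$$
such that $r\circ\mu^{*}=\id$ and $r$ commutes with restriction to $G_{1}$. In particular, a class in $\HH^{\bullet}(G_{1},M)$ extends to $G$ if and only if it extends to $G_{1}\rtimes G_{\0}$.
\end{theorem}

\begin{proof}
Let $\rho$ be half the sum of the positive roots of $G_{\0}$. Since $p$ is odd, $(p-1)\rho$ is a character of the maximal torus. The Steinberg module $\St=L((p-1)\rho)$ is simple and projective over $(G_{\0})_{1}$ \cite[II.3.18, II.10.2]{Jan}. Put $F=\nu^{*}\End_{k}(\St)$. Then $F^{J}=k\cdot\id$ and $\HH^{i}(J,F)=0$ for $i>0$. Let $\iota$ denote the map on cohomology induced by $k\to F$, $1\mapsto\id$.

The group $J$ acts trivially on $\mu^{*}M$. So the LHS spectral sequence for $J\subseteq\Gt$ with coefficients in $\mu^{*}M\otimes F$ has a single nonzero row. Its edge map
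$$\iota\circ\mu^{*}:\HH^{\bullet}(G,M)\to\HH^{\bullet}(\Gt,\mu^{*}M\otimes F)$$
is therefore an isomorphism. Define $r=(\iota\circ\mu^{*})^{-1}\circ\iota$. Clearly $r\circ\mu^{*}=\id$.

For any class $c$ one has $\iota(c)=\iota(\mu^{*}r(c))$. Restrict this equation to $G_{1}=\ker\nu$. This subgroup acts trivially on $F$, so over $G_{1}$ the map $k\to F$ splits and $\iota$ is injective. Hence $c$ and $r(c)$ have the same restriction to $G_{1}$.
\end{proof}

\subsection{Classes coming from $\g_{\0}$} Let $U=U(\g)$, and let $u$ be the restricted enveloping superalgebra. Then $G_{1}$-modules are $u$-modules, and $\Gt$-modules are $u$-modules with a compatible rational action of $G_{\0}$.

The elements $x^{p}-x^{[p]}$ with $x\in\g_{\0}$ are central in $U$. They span a $G_{\0}$-submodule $\z\cong\g_{\0}^{(1)}$, which we regard as a $\Gb$-module. By the PBW theorem, $U$ is free over the polynomial algebra $S(\z)$, and $u=U/\z U$. We place $\z^{*}$ in degree $2$.

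\begin{proposition}\label{P:even}
There is a homomorphism of graded algebras $\phi':S(\z^{*})\to\HH^{\bullet}(G_{1},k)$ with the following properties.
\begin{itemize}
\item[(a)] For each $a\geq 0$, the map $\phi':S^{a}(\z^{*})\to\HH^{2a}(G_{1},k)$ is the restriction to $G_{1}$ of an even class in $\Ext^{2a}_{G}(S^{a}(\z^{*}),k)=\HH^{2a}(G,\Gamma^{a}(\z))$.
\item[(b)] Let $N$ be a complex of $G_{1}$-modules in nonnegative degrees. Let $C$ be a finitely generated commutative algebra, graded in even nonnegative degrees, which acts on $N$ by even $G_{1}$-linear chain maps. If $\Ext^{\bullet}_{U}(k,N)$ is finitely generated over $C$, then $\HH^{\bullet}(G_{1},N)$ is finitely generated over $S(\z^{*})\otimes C$.
\end{itemize}
\end{proposition}

\begin{proof}
We proceed in four steps.

\vskip .2cm\noindent
(1) \emph{A dg algebra replacing $u$.} Let $\Lambda$ be the exterior algebra on a copy of $\z$ placed in degree $-1$, with zero differential. Let $K=U\otimes\Lambda$ be the Koszul complex of $\z\subseteq U$. There are $G_{\0}$-equivariant maps of dg algebras
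$$u\longleftarrow K\longrightarrow\Lambda .$$
The first is a quasi-isomorphism, because $U$ is free over $S(\z)$. The second is induced by the augmentation of $U$. It commutes with the differentials because the augmentation vanishes on $\z$.

For a bounded above dg $K$-module $X$, let
$$\Theta(X)=\bigoplus_{i\geq 0}u\otimes K^{\otimes i}\otimes X[i]$$
be the two-sided bar construction. It is a bounded above complex of free $u$-modules. If $X$ is $G_{\0}$-equivariant, then $\Theta(X)$ is a complex of $\Gt$-modules. The functor $\Theta$ is exact and preserves quasi-isomorphisms. If $X$ is a complex of $u$-modules, then the augmentation $\Theta(X)\to X$ is a quasi-isomorphism, since $K\to u$ is one.

\vskip .2cm\noindent
(2) \emph{Definition of $\phi'$.} Let $Y=\Lambda\otimes\Gamma(\z)$, with $\Gamma^{a}(\z)$ in degree $-2a$. Give it the Koszul differential
$$\Lambda^{j}\otimes\Gamma^{a}(\z)\to\Lambda^{j+1}\otimes\Gamma^{a-1}(\z).$$
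Then $Y$ is an equivariant dg $\Lambda$-module, and we view it as a $K$-module through $K\to\Lambda$. The projections
$$\pi_{a}:Y\to\Gamma^{a}(\z)[2a]$$
are equivariant maps of dg $K$-modules, where $K$ acts on the target by its augmentation. The map $\pi_{0}:Y\to k$ is a quasi-isomorphism. Thus $\Theta(Y)$ is a free resolution of the $u$-module $k$.

The algebra $S(\z^{*})$ acts on $\Gamma(\z)$ by contraction. It therefore acts on $Y$, and on $\Theta(Y)$, by chain maps. Define $\phi'(f)\in\Ext^{\bullet}_{u}(k,k)$ to be the class of the chain map given by $f$. This is an algebra homomorphism.

\vskip .2cm\noindent
(3) \emph{Proof of (a).} The diagram of complexes of $\Gt$-modules
$$k\xleftarrow{\ \sim\ }\Theta(Y)\xrightarrow{\ \Theta(\pi_{a})\ }\Theta(\Gamma^{a}(\z)[2a])\longrightarrow\Gamma^{a}(\z)[2a]$$
defines a class $\tilde{c}_{a}\in\HH^{2a}(\Gt,\mu^{*}\Gamma^{a}(\z))$. For $f\in S^{a}(\z^{*})$ one has $\langle f,\pi_{a}(-)\rangle=\pi_{0}\circ f$. So $\tilde{c}_{a}$ restricts on $G_{1}$ to the component of $\phi'$ of degree $2a$. By Theorem~\ref{T:extend}, the class $r(\tilde{c}_{a})\in\HH^{2a}(G,\Gamma^{a}(\z))$ has the same restriction.

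\vskip .2cm\noindent
(4) \emph{Proof of (b).} Let $P\to k$ be a free resolution over $U$. One has $\Lambda\cong K\otimes_{U}k$, and $K$ is a bounded complex of free $U$-modules. This gives quasi-isomorphisms
$$\Theta(\Lambda)\longleftarrow\Theta(K\otimes_{U}P)=\Theta(K)\otimes_{U}P\longrightarrow u\otimes_{U}P$$
between bounded above complexes of free $u$-modules. Hence the cohomology of $\Hom_{u}(\Theta(\Lambda),N)$ is $\Ext^{\bullet}_{U}(k,N)$, naturally in $N$.

The complex $\Hom_{u}(\Theta(Y),N)$ computes $\HH^{\bullet}(G_{1},N)$, and it is a dg module over $S(\z^{*})\otimes C$. Filter $Y$ by the submodules $\Lambda\otimes\Gamma^{\leq a}(\z)$, whose successive quotients are $\Lambda\otimes\Gamma^{a}(\z)[2a]$. The induced filtration on $\Hom_{u}(\Theta(Y),N)$ is finite in each degree. We obtain a convergent spectral sequence of $S(\z^{*})\otimes C$-modules
$$E_{1}=S(\z^{*})\otimes\Ext^{\bullet}_{U}(k,N)\Rightarrow\HH^{\bullet}(G_{1},N),$$
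in which $S(\z^{*})$ acts on $E_{1}$ by multiplication on the first factor. By hypothesis $E_{1}$ is a noetherian module. So is its subquotient $E_{\infty}$, and therefore so is the abutment.
\end{proof}

\subsection{Classes coming from $\g_{\1}$} Let $S'\subseteq S$ be the graded subalgebra spanned by the elements $f^{p}$ with $f\in S^{b}$ and $b$ even. It is finitely generated and purely even, and it lies in even degrees. Moreover $S$ is finite over $S'$.

The group $G_{\0}$ acts on $S'$ through $\Gb$, so $S'$ is a $G$-algebra. By Frobenius reciprocity, the inclusion $S'\subseteq S$ gives a map of graded $G$-algebras $S'\to\Omega$. Its image consists of $G_{1}$-invariant forms.

These forms are closed. Indeed, $(\Omega^{j})^{G_{1}}$ embeds in $S^{j}$, so it has parity $j$. Since $d$ is an even map, it vanishes on $\Omega^{G_{1}}$. Thus we have maps of dg algebras of $G$-modules
\begin{equation}\label{E:odd}
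S'\longrightarrow\Omega\xleftarrow{\ \sim\ }k,
\end{equation}
where $S'$ has zero differential. They define classes in $\Ext_{G}^{j}((S')^{j},k)$. The restrictions of these classes to $G_{1}$ form an algebra homomorphism $\phi'':S'\to\HH^{\bullet}(G_{1},k)$.

Set $R=S(\z^{*})\otimes S'$ and $\phi=\phi'\cdot\phi''$. Then $R$ is a finitely generated commutative $\Gb$-algebra. Its graded components $R^{j}$ are finite-dimensional, and they vanish for odd $j$.

\begin{theorem}\label{T:universal}
The algebra homomorphism $\phi:R\to\HH^{\bullet}(G_{1},k)$ has the following properties.
\begin{itemize}
\item[(a)] Each component $R^{j}\to\HH^{j}(G_{1},k)$ is the restriction of an even class $c_{j}\in\Ext^{j}_{G}(R^{j},k)$. In particular, $\phi$ is $\Gb$-equivariant.
\item[(b)] Let $A$ be a finitely generated $G$-algebra and $M$ a finitely generated $(A,G)$-module. Then $\HH^{\bullet}(G_{1},M)$ is a finitely generated $R\otimes A^{[1]}$-module.
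\end{itemize}
\end{theorem}

\begin{proof}
(a) Take cup products of the classes in Proposition~\ref{P:even}(a) with those defined by (\ref{E:odd}).

(b) Put $C=S'\otimes A^{[1]}$ and $N=\Omega\otimes M$. The algebra $C$ acts on $N$ by $G_{1}$-linear chain maps. Under the isomorphism $\HH^{\bullet}(G_{1},N)\cong\HH^{\bullet}(G_{1},M)$, the subalgebra $S'$ acts by cup product through $\phi''$. By Proposition~\ref{P:even}(b), it suffices to show that $\Ext^{\bullet}_{U}(k,N)$ is finitely generated over $C$.

By (R4) and the tensor identity, $N^{j}\cong\Hom_{U(\g_{\0})}(U,S^{j}\otimes M)$. Filtering $N$ by degree and applying Shapiro's lemma gives a first quadrant spectral sequence of $C$-modules
$$E_{1}=\Ext^{\bullet}_{U(\g_{\0})}(k,S\otimes M)\Rightarrow\Ext^{\bullet}_{U}(k,N).$$
Here $C$ acts on $E_{1}$ by multiplication on $S\otimes M$. The Chevalley--Eilenberg complex exhibits $E_{1}$ as a subquotient of $\Lambda^{\bullet}(\g_{\0}^{*})\otimes S\otimes M$. This is a finitely generated $C$-module by Lemma~\ref{L:inv}(a), and the assertion follows.
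\end{proof}

\section{Finite generation}\label{S:fg}

\subsection{The connected case}

\begin{proposition}\label{P:conn}
Theorem~\ref{T:main} holds when $G_{\0}$ is a smooth connected reductive group.
\end{proposition}

\begin{proof}
Consider the LHS spectral sequence
$$E_{2}^{i,j}(M)=\HH^{i}(\Gb,\HH^{j}(G_{1},M))\Rightarrow\HH^{i+j}(G,M).$$
It is a module over the spectral sequence of algebras $E(A)$. Put $C=R\otimes A^{[1]}$, graded by the degree in $R$, and put $D=\HH^{\bullet}(\Gb,C)$. The equivariant algebra map $C\to\HH^{\bullet}(G_{1},A)$ induces an algebra map $D\to E_{2}(A)$. By Theorem~\ref{T:universal}(b) and (R1), $D$ is finitely generated, and $E_{2}(A)$ and $E_{2}(M)$ are noetherian $D$-modules.

We claim that the image of $D$ consists of permanent cycles. Tensor the class $c_{j}$ of Theorem~\ref{T:universal}(a) with the inclusion $A^{[1]}\to A$. This gives a morphism $C^{j}[-j]\to A$ in the derived category of $G$-modules. Since $G_{1}$ acts trivially on $C^{j}$, it corresponds by adjunction to a morphism
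$$C^{j}[-j]\longrightarrow R\Hom_{G_{1}}(k,A)$$
in the derived category of $\Gb$-modules. On cohomology in degree $j$, this morphism is the given map $C^{j}\to\HH^{j}(G_{1},A)$.

Now compare the hypercohomology spectral sequences for $\Gb$. That of the target is $E(A)$. That of the source has the single row $\HH^{\bullet}(\Gb,C^{j})$, so all its differentials vanish. The claim follows by naturality.

Consequently the differentials of $E(A)$ and $E(M)$ are $D$-linear up to sign. So $E_{\infty}(A)$ and $E_{\infty}(M)$ are noetherian $D$-modules. It follows that $E_{\infty}(A)$ is a finitely generated algebra, and that $E_{\infty}(M)$ is a finitely generated module over it. The filtrations on the abutments are finite in each degree. Therefore lifts of homogeneous generators generate $\HH^{\bullet}(G,A)$ and $\HH^{\bullet}(G,M)$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}} A faithful representation embeds $G$ as a closed subgroup of some $G'=GL(m|n)$. By Richardson's theorem \cite{Ric}, $G'_{\0}/(G_{\0})_{\mathrm{red}}$ is affine. This variety maps onto $G'_{\0}/G_{\0}$ by a finite morphism, so $G'_{\0}/G_{\0}$ is affine by Chevalley's theorem. By (R3), the functor $\ind_{G}^{G'}$ is exact. Set
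$$A'=\ind_{G}^{G'}A=(k[G']\otimes A)^{G},\qquad M'=\ind_{G}^{G'}M=(k[G']\otimes M)^{G}.$$
By Lemma~\ref{L:inv}(b), $A'$ is a finitely generated $G'$-algebra and $M'$ is a finitely generated $(A',G')$-module. Shapiro's lemma gives isomorphisms
$$\HH^{\bullet}(G',A')\cong\HH^{\bullet}(G,A),\qquad\HH^{\bullet}(G',M')\cong\HH^{\bullet}(G,M).$$
They respect products, because they are given by restriction to $G$ followed by evaluation at the identity. Proposition~\ref{P:conn} applied to $G'$ completes the proof. \qed

\subsection{Proof of Corollary~\ref{C:class}}\label{SS:class} It is clear that (b) implies (a). For $p>0$, Theorem~\ref{T:main} shows that (c) implies (b).

Suppose that $p=0$ and that all $G$-modules are completely reducible. Then higher cohomology vanishes. Write $A$ as a quotient of the free supercommutative algebra $S(E)$ on a finite-dimensional $G$-module $E$. The algebra $S(E)$ is noetherian and has a Reynolds operator, so Hilbert's argument shows that $S(E)^{G}$ is finitely generated. It surjects onto $A^{G}$. Hence (c) implies (b) in this case too.

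Now assume (a). Let $\epsilon:E\to k$ be an even surjection of finite-dimensional $G$-modules. It makes $k[t]=S(k)$ into an $(S(E),G)$-module. Applying (a) to the square-zero extension $S(E)\oplus k[t]$ shows that $k[t]$ is finite over $S(E)^{G}$. So there are $d>0$ and $f\in S^{d}(E)^{G}$ such that $f$ maps to $t^{d}$.

If $p>0$, apply this to the modules for $G/G_{r}$ with $r$ large. By (R2), $G$ is quasi-reductive.

If $p=0$, let $\partial$ be the $G$-equivariant derivation of $S(E)$ that extends $\epsilon$. Then $\partial^{d-1}f\in E^{G}$, and $\epsilon(\partial^{d-1}f)=d!\neq 0$. Thus every such $\epsilon$ splits, and all $G$-modules are completely reducible. \qed

\subsection{Parabolic subgroups and support varieties} The next result applies to subgroups that need not be quasi-reductive.

\begin{corollary}\label{C:par}
Let $G$, $A$ and $M$ be as in Theorem~\ref{T:main}. Let $P$ be a closed subgroup such that $G_{\0}/P_{\0}$ is projective, and let $N$ be a finite-dimensional $P$-module. Then $\HH^{\bullet}(P,M\otimes N)$ is a finitely generated $\HH^{\bullet}(G,A)$-module. In particular, $\HH^{\bullet}(P,A)$ is a finitely generated algebra.
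\end{corollary}

\begin{proof}
By (R3), the modules $R^{j}\ind_{P}^{G}N$ are finite-dimensional and vanish for large $j$. The spectral sequence of $\HH^{\bullet}(G,A)$-modules
$$E_{2}^{i,j}=\HH^{i}(G,M\otimes R^{j}\ind_{P}^{G}N)\Rightarrow\HH^{i+j}(P,M\otimes N)$$
therefore has finitely many nonzero rows. Each row is noetherian by Theorem~\ref{T:main}.
\end{proof}

Taking $A=k$, we see that $\Ext^{\bullet}_{P}(N,N')$ is a finitely generated $\HH^{\bullet}(P,k)$-module for all finite-dimensional $P$-modules $N$ and $N'$. This includes the case $P=G$. Let $J_{P}(N)$ be the annihilator of $\id\in\Ext^{0}_{P}(N,N)$ in $\HH^{\bullet}(P,k)$. The ring $\HH^{\bullet}(P,k)$ is commutative modulo its nilradical. The \emph{support variety} of $N$ is
$$\V_{P}(N)=\operatorname{MaxSpec}\big(\HH^{\bullet}(P,k)/J_{P}(N)\big).$$

\section{BBW parabolics in odd characteristic}\label{S:bbw}

\subsection{}\label{SS:setup} In this section $G$ is $GL(m|n)$ with $m\leq n$, or $Q(m)$.

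For $GL(m|n)$, let $B$ be the stabilizer of a flag whose first $m$ subquotients have dimension $(1|1)$ and whose remaining subquotients have dimension $(0|1)$. For $Q(m)$, let $B$ be a Borel subgroup. These are the BBW parabolics of \cite{GGNW}. There is a cocharacter $\gamma$ such that $B$ is the subgroup of nonnegative $\gamma$-weights. The centralizer $L$ of $\gamma$ is $GL(1|1)^{m}\times\mathbb{G}_{m}^{n-m}$, respectively $Q(1)^{m}$. Its even subgroup $T$ is a torus. Write $\fl=\operatorname{Lie}L$.

Let $\e_{\1}\subseteq\fl_{\1}$ be the span of the matrices $E_{i,m+i}+E_{m+i,i}$ for $1\leq i\leq m$. Let $W_{\e}$ be the group of signed permutations of these matrices for $GL(m|n)$, and the group of permutations for $Q(m)$. Every element of $W_{\e}$ is induced by an element of $G_{\0}$.

Let $x\in\e_{\1}$ and let $M$ be an $L$-module. The operator $x^{2}=\frac{1}{2}[x,x]$ is semisimple on $M$. Define $M_{x}$ to be the homology of $x$ on the kernel of $x^{2}$ (cf.\ \cite{GHSS}). On an eigenspace of $x^{2}$ with eigenvalue $\lambda\neq 0$, the operator $h=x/2\lambda$ satisfies $[x,h]=\id$. It follows that
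\begin{equation}\label{E:homotopy}
M_{x}=0\iff [x,h]=\id\ \text{ for some odd }h\in\End_{k}(M).
\end{equation}
Together with the K\"unneth formula on the kernels of $x^{2}$, this gives $(M\otimes N)_{x}\cong M_{x}\otimes N_{x}$.

The $G_{\0}$-module $\g_{\1}$ is a space of representations of a quiver, so $S$ has a good filtration \cite{Don}. Thus $\HH^{i}(G_{\0},S)=0$ for $i>0$, and (\ref{E:dR}) yields
\begin{equation}\label{E:ring}
\HH^{j}(G,k)\cong(S^{j})^{G_{\0}},\quad\text{which has parity }j.
\end{equation}
Similarly $\HH^{\bullet}(L,k)\cong k[\fl_{\1}]^{T}$. Restriction from $G$ to $L$ is restriction of functions.

\subsection{Proof of Theorem~\ref{T:bbw}(a)} Let $P$ be a parabolic subgroup, and let $\mathcal{N}$ be the bundle on $G_{\0}/P_{\0}$ attached to $(\g_{\1}/\mathfrak{p}_{\1})^{*}$. Suppose that $\HH^{i}(\Lambda^{j}\mathcal{N})$ vanishes for $i\neq j$, and is a trivial $G_{\0}$-module of dimension $b_{j}$ for $i=j$. We claim that
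\begin{equation}\label{E:split}
R\ind_{P}^{G}k\cong\bigoplus_{j}(\Pi^{j}k)^{\oplus b_{j}}[-j].
\end{equation}

In the spectral sequence of the filtration in (R3), the terms of cohomological degree $j$ have parity $j$. The differentials are even, so they vanish. Hence $R^{j}\ind_{P}^{G}k$ is a trivial $G_{\0}$-module of dimension $b_{j}$ and of parity $j$. The odd elements of $\g$ must act on it by zero, so it is a trivial $G$-module. The obstructions to splitting the truncations of $R\ind_{P}^{G}k$ are even classes in $\Ext_{G}^{j-i+1}(\Pi^{j}k,\Pi^{i}k)$. These vanish by (\ref{E:ring}), and (\ref{E:split}) follows.

For $Q(m)$ take $P=B$. Then $\mathcal{N}$ is the cotangent bundle of the flag variety. The hypothesis holds, with $b_{j}$ equal to the number of elements of length $j$ in $\Sigma_{m}$ \cite[II.6.18]{Jan}. This proves (a) in that case.

For $GL(m|n)$ we use induction on $m$. The case $m=0$ is Kempf's theorem. For $m>0$, let $P\supseteq B$ be the stabilizer of a subspace of dimension $(1|1)$. Then $G_{\0}/P_{\0}=\mathbb{P}^{m-1}\times\mathbb{P}^{n-1}$, and
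$$\Lambda^{j}\mathcal{N}\cong\bigoplus_{a+b=j}\Omega^{b}_{\mathbb{P}^{m-1}}(b-a)\boxtimes\Omega^{a}_{\mathbb{P}^{n-1}}(a-b).$$
On projective space over any field, $\Omega^{a}(c)$ has no cohomology for $0<c\leq a$. So only the terms with $a=b\leq m-1$ contribute, and each gives one trivial module in degree $2a$. By (\ref{E:split}),
$$R\ind_{P}^{G}k\cong\bigoplus_{a=0}^{m-1}k[-2a].$$
The complex $R\ind_{B}^{P}k$ is inflated from the corresponding complex for $GL(m-1|n-1)$. Statement (a) follows by induction and the transitivity of $R\ind$. \qed

\subsection{Supports for $L$} For $x\in\fl_{\1}$, write $[x]$ for the corresponding point of $\operatorname{MaxSpec}k[\fl_{\1}]^{T}$. Every point is of the form $[x]$ with $x\in\e_{\1}$.

\begin{lemma}\label{L:rank}
Let $M$ be a finite-dimensional $L$-module and let $x\in\e_{\1}$. Then $[x]\in\V_{L}(M)$ if and only if $M_{x}\neq 0$.
\end{lemma}

\begin{proof}
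Since $T$ is a torus, $\Ext^{\bullet}_{L}(M,M)$ is computed by the row $i=0$ of (\ref{E:dR}). So $f\in k[\fl_{\1}]^{T}$ lies in $J_{L}(M)$ exactly when
$$f(y)\id=[y,h(y)]\qquad\text{for all }y\in\fl_{\1},$$
for some $T$-equivariant polynomial map $h$ from $\fl_{\1}$ to the odd endomorphisms of $M$. If such an $f$ has $f(x)\neq 0$, then $M_{x}=0$ by (\ref{E:homotopy}).

Conversely, suppose that $M_{x}=0$, and choose an odd $h_{0}$ with $[x,h_{0}]=\id$. The stabilizer of $x$ in $T$ is diagonalizable, so we may assume that it fixes $h_{0}$. The orbit $Tx$ is closed. Hence $h_{0}=h(x)$ for some equivariant polynomial map $h$ as above.

Put $a(y)=[y,h(y)]$. The element $[y,y]\in\operatorname{Lie}T$ annihilates $y$, so by equivariance it commutes with $h(y)$. Therefore $a(y)$ commutes with $y$. Let $f(y)$ and $q(y)$ be the determinant and the adjugate of $a(y)$. By the Cayley--Hamilton theorem, $q(y)$ is a polynomial in $a(y)$, so it also commutes with $y$. Thus
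$$f(y)\id=a(y)q(y)=[y,h(y)q(y)].$$
So $f\in J_{L}(M)$, while $f(x)=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:bbw}(b) and (c)} Conjugation by $\gamma$ acts trivially on $\HH^{\bullet}(B,k)$. The part of weight zero in the Hochschild complex of $B$ is the Hochschild complex of $L$. Hence restriction and inflation identify $\HH^{\bullet}(B,k)$ with $\HH^{\bullet}(L,k)$.

Under this identification $J_{B}(M)\subseteq J_{L}(M)$. The $B$-module $M$ has a finite filtration whose quotients are its $\gamma$-weight spaces, inflated from $L$. An element of $J_{L}(M)$ annihilates the identity of each quotient, so some power of it lies in $J_{B}(M)$. Therefore $\V_{B}(M)=\V_{L}(M)$.

By part (a), the unit $k\to R\ind_{B}^{G}k$ splits. So restriction $\Ext^{\bullet}_{G}(M,M)\to\Ext^{\bullet}_{B}(M,M)$ is injective, and $J_{G}(M)$ is the preimage of $J_{B}(M)$. By Corollary~\ref{C:par}, $\HH^{\bullet}(B,k)$ is finite over $\HH^{\bullet}(G,k)$. Thus $\V_{G}(M)$ is the image of $\V_{B}(M)$. By Lemma~\ref{L:rank}, it is the image of $\{x\in\e_{\1}:M_{x}\neq 0\}$.

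This set is stable under $W_{\e}$, because $M$ is a $G_{\0}$-module. The orbits of $W_{\e}$ on $\e_{\1}$ are separated by $G_{\0}$-invariants. For $Q(m)$ one uses the characteristic polynomial of the odd block, and for $GL(m|n)$ that of the product of the two odd blocks. This proves (b). Part (c) follows from (b) and the isomorphism $(M\otimes N)_{x}\cong M_{x}\otimes N_{x}$. \qed

\subsection{} Two questions are left open by these results.
\vskip .2cm\noindent
(5.5.1) For the orthosymplectic, periplectic and exceptional supergroups, in which odd characteristics does $k\to R\ind_{B}^{G}k$ split?
\vskip .2cm\noindent
(5.5.2) Does Theorem~\ref{T:main} hold for affine group schemes of finite type in the Verlinde category $\operatorname{Ver}_{p}$ whose underlying ordinary group is reductive?

\end{document}
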